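\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\jz}{\langle z\rangle}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{The zero dispersion limit for KdV and defocusing NLS with general data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Korteweg--de Vries equation (KdV) and the defocusing cubic nonlinear Schr\"odinger equation (NLS) with small dispersion. For every real $L^2$ datum, on the line or on the circle, we show that the KdV solutions have a weak limit at all times as the dispersion tends to zero, and we characterize this limit. More generally, convergence of the local density of states propagates in time, and the limit obeys the kinetic equation for soliton gases. For NLS the mass density converges for all WKB data with $H^1$ amplitude and Lipschitz phase.
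\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This article concerns the limit $\eps\to0$ for the KdV equation
\begin{equation}\label{kdv}
u_t-6uu_x+\eps^2u_{xxx}=0,\qquad u(0)=u_0,
\end{equation}
with real solutions on the line or on the circle, and for the defocusing NLS equation
\begin{equation}\label{nls}
i\eps u_t+\eps^2u_{xx}-2|u|^2u=0
\end{equation}
on the line. The substitution $(x,t)\to(\eps x,\eps t)$ removes $\eps$ from both, so the limit describes the usual flows on large scales.

The KdV flow conserves the $L^2$ norm, so the solutions $u^\eps$ have weak limit points. For smooth data these solve the inviscid Burgers equation until it breaks down. Afterwards $u^\eps$ oscillates with wavelength $\eps$, and the equation for the weak limit no longer closes. The zero dispersion problem asks whether there is nevertheless only one limit point. Since the work of Lax and Levermore \cite{LL} this has been known for data of special shapes. Here we prove it for all data. The following statement avoids spectral theory; a more general one, which also identifies the limit, is Theorem~\ref{t:main}.

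\begin{theorem}\label{t:kdv}
Let $u_0$ be a real function in $L^2(\R)$ or in $L^2(\T)$, and let $u^\eps$ be the solution of \eqref{kdv}. Then there is a function $U$ with the following properties:
\begin{enumerate}
\item $u^\eps(t)\to U(t)$ weakly in $L^2$ as $\eps\to0$, uniformly on bounded time intervals.
\item The limit is the same if $u_0$ is replaced by real data $u_0^\eps$ which converge to $u_0$ in $L^2$.
\item The map $u_0\mapsto U(t)$ is continuous from the norm topology to the weak topology of $L^2$.
\end{enumerate}
\end{theorem}

The same method gives the semiclassical limit for NLS, past shocks and with vacuum allowed.

\begin{theorem}\label{t:nls}
Let $a\in H^1(\R)$, let $S$ be a real Lipschitz function, and let $u^\eps$ solve \eqref{nls} with $u^\eps(0)=ae^{iS/\eps}$. Then $|u^\eps(t)|^2$ converges weakly in $L^2$ as $\eps\to0$, uniformly on bounded time intervals. The current $\eps\im(\bar u^\eps u^\eps_x)$ converges in $\mathcal D'(\R^2)$.
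\end{theorem}

Theorem~\ref{t:main} also allows KdV data which already oscillate on the scale $\eps$, such as superpositions of $O(1/\eps)$ solitons. It shows that the initial local density of states alone determines the limit at all later times. In Theorem~\ref{t:kinetic} we deduce the kinetic equation for soliton gases. All our results concern weak limits. We obtain neither rates nor a description of the oscillations.

Lax and Levermore \cite{LL} found the KdV limit for nonpositive data with a single minimum. They replace $u_0$ by a reflectionless potential with WKB scattering data and arrive at a constrained variational problem. Venakides treated a positive bump \cite{V1} and a class of periodic data \cite{V2}. Riemann--Hilbert methods give much finer asymptotics, again under assumptions on the shape of the data and on analyticity; see \cite{DVZ,CG}. For NLS, Grenier \cite{Gr} treated smooth data before singularities form, and Jin, Levermore and McLaughlin \cite{JLM} extended the Lax--Levermore theory to single well data on a nonzero background. For the Benjamin--Ono equation, G\'erard \cite{Ge} reached all data in $L^2\cap L^\infty$ by means of an explicit solution formula. To our knowledge, Theorem~\ref{t:kdv} was open even for general $u_0\in C_0^\infty$.

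The kinetic equation was proposed by Zakharov \cite{Za} for dilute gases and derived formally by El \cite{El} for dense ones. Rigorous results include the analysis of a special KdV gas in \cite{GGJM} and Aggarwal's formula for the effective velocities in the Toda lattice at thermal equilibrium \cite{Ag}.

Our starting point is an idea of Koch and Tataru \cite{KT}. Away from the spectrum, the logarithm of the transmission coefficient is controlled by $L^2$ type norms of the potential. What happens on the spectrum is then recovered by potential theory, without constructing scattering data. In \cite{KT} this produces conserved energies. We apply it to a version of that logarithm which is resolved in $x$ and $t$. The new observation is that, in the limit $\eps\to0$, the absolute value of its increment between any two points of space-time is subharmonic in the entire spectral plane. This property turns out to determine the evolution.

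Several other ingredients have precedents. Subharmonicity of Lyapunov exponents is due to Craig and Simon \cite{CS}, and the use of Weyl functions to express these exponents goes back to \cite{JM,Ko}. Our uniqueness proof, which compares two solutions with a one parameter family of known ones, is in the spirit of Kruzhkov \cite{Kr}. Integrated densities of states were used to solve the kinetic equations themselves in \cite{HD}.

Section~\ref{s:outline} introduces the main objects and states the full theorem. Sections~\ref{s:weyl}--\ref{s:proof} prove it, along with Theorem~\ref{t:kdv}. Section~\ref{s:kinetic} derives the kinetic equation, and Section~\ref{s:nls} treats NLS.

\section{An outline of the argument}\label{s:outline}

We write $z=\xi+i\eta$ for the spectral parameter and $\kappa=\sqrt z=\alpha+i\beta$ for its principal square root. We set $\jz=1+|z|$ and $\|f\|_{L^r_{ul}}=\sup_y\|f\|_{L^r(y,y+1)}$.

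\begin{definition}
A \emph{bounded family} is a sequence $u^\eps$, $\eps=\eps_n\to0$, of real smooth global solutions of \eqref{kdv} such that
\[
\sup_{\eps,t}\|u^\eps(t)\|_{L^2_{ul}}\le K<\infty,
\]
and such that for each $\eps$ and $T$ the function $u^\eps$ and each of its derivatives are bounded on $\R\times[-T,T]$.
\end{definition}

The bounds on derivatives need not be uniform in $\eps$. Implicit constants below depend on $K$ only, unless stated otherwise. We often drop the superscript $\eps$.

\subsection{Weyl solutions and the transmission coefficient}

Equation \eqref{kdv} is the compatibility condition for the system
\begin{equation}\label{lax}
\eps\Psi_x=\begin{pmatrix}0&1\\u+z&0\end{pmatrix}\Psi,\qquad
\eps\Psi_t=\begin{pmatrix}-\eps u_x&2u-4z\\(2u-4z)(u+z)-\eps^2u_{xx}&\eps u_x\end{pmatrix}\Psi .
\end{equation}
Here $\Psi=(\psi,\eps\psi_x)$, and the first equation reads $(-\eps^2\partial_x^2+u)\psi=-z\psi$. For two points $P=(x,t)$ and $P'=(x',t')$ let $M(P,P';z)$ be the transfer matrix, defined by $\Psi(P)=M\Psi(P')$. It is entire in $z$, with $\det M=1$ and $M(\bar z)=\overline{M(z)}$.

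Let $\eta>0$. By Weyl's theory \cite{LS}, at $t=0$ there are solutions $\Psi_\pm$ which are square integrable near $\pm\infty$. They are unique and holomorphic in $z$ once we require $\psi_\pm(0,0)=1$. We extend them in time by \eqref{lax}. The second matrix in \eqref{lax} is bounded on strips, so they remain square integrable near $\pm\infty$.

For $\Psi=\Psi_-$ put $H=\im(\Psi_2\bar\Psi_1)$. Then \eqref{lax} gives
\begin{equation}\label{H}
\eps H_x=\eta|\Psi_1|^2,\qquad \eps H_t=\eta\big(4|\Psi_2|^2-(2u+8\xi)|\Psi_1|^2\big).
\end{equation}
In particular $H=\frac\eta\eps\int_{-\infty}^x|\psi_-|^2>0$. Thus $\psi_-$ does not vanish, and the same holds for $\psi_+$. The Weyl functions $m_\pm=\eps\partial_x\psi_\pm/\psi_\pm$ satisfy $\im m_+<0<\im m_-$. Our main object is
\begin{equation}\label{gamma}
\gamma^\eps(x,t;z)=\frac\eps2\log\frac{H(x,t;z)}{H(0,0;z)},
\end{equation}
extended to $\eta<0$ by $\gamma^\eps(\bar z)=\gamma^\eps(z)$. If $u$ is a Schwartz function with transmission coefficient $T$, then
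\[
\lim_{R\to\infty}\big(\gamma^\eps(R,t)-\gamma^\eps(-R,t)-2R\real\kappa\big)=-\eps\log|T|.
\]
So $\gamma^\eps$ records how the conserved quantity of \cite{KT} is distributed in space.

We also use the normalized counting measure
\[
\nu^\eps(t;x_1,x_2)=\eps\sum\delta_z,
\]
where $-z$ runs over the Dirichlet eigenvalues of $-\eps^2\partial_x^2+u^\eps(t)$ on $(x_1,x_2)$. Its limit is the local density of states.

\subsection{The limiting problem}

Let $\mathcal H$ be the space of real harmonic functions on $\C\setminus\R$ with $v(\bar z)=v(z)$. We call a function on $\C\setminus\R$ \emph{subharmonic in $\C$} if it is locally integrable in $\C$ and its distributional Laplacian is nonnegative. It then has a unique subharmonic representative.

\begin{definition}
A \emph{profile} is a family $\Gamma(y)\in\mathcal H$, $y\in\R$, which is continuous in $y$ with values in $L^\infty_{loc}(\C)$, and such that for each nonreal $z$ the function $y\mapsto\Gamma(y;z)$ is nondecreasing and tends to $\pm\infty$ as $y\to\pm\infty$.
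\end{definition}

Given a profile $\Gamma$ and a point $(x,t)$, we look for $v\in\mathcal H$ such that
\begin{enumerate}
\item[(P1)] $|v-\Gamma(y)|$ is subharmonic in $\C$ for every $y\in\R$;
\item[(P2)] $v=O(\jz^2)$, and $v-\real(\kappa x-4\kappa^3t)\to0$ as $z\to\infty$ along each nonreal ray.
\end{enumerate}
Informally, (P1) is a free boundary condition on the real line: the pair $(\partial_\eta v,v)$ must lie on the monotone curve $y\mapsto(\partial_\eta\Gamma(y),\Gamma(y))$. For WKB data this curve is a staircase with one step for each classically allowed interval. A single step corresponds to the two constraints in the Lax--Levermore problem.

\begin{theorem}\label{t:main}
Let $u^\eps$ be a bounded family such that
\begin{equation}\label{init}
\gamma^\eps(y,0;z)\to\Gamma(y;z)\qquad\text{for all }y\in\R,\ z\notin\R .
\end{equation}
Then $\Gamma$ is a profile, and the following hold:
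\begin{enumerate}
\item For each $(x,t)$ the problem \textup{(P1)--(P2)} has exactly one solution $\gamma(x,t)$, and $\gamma^\eps\to\gamma$ locally uniformly in $\R^2\times(\C\setminus\R)$.
\item For each $t$, $u^\eps(t)$ converges weakly in $L^2_{loc}$ to the function $U(t)$ given by the trace formula
\begin{equation}\label{trace}
\int_{x_1}^{x_2}U(x,t)\,dx=\lim_{\tau\to\infty}4\tau\big(\gamma(x_2,t;2i\tau^2)-\gamma(x_1,t;2i\tau^2)-\tau(x_2-x_1)\big).
\end{equation}
\item For each $t$ and $x_1<x_2$ we have, vaguely,
\begin{equation}\label{dos}
\nu^\eps(t;x_1,x_2)\to\frac1{2\pi}\Delta_z\big(\gamma(x_2,t)-\gamma(x_1,t)\big).
\end{equation}
\end{enumerate}
\end{theorem}

The hypothesis \eqref{init} is checked by means of the next statement.

\begin{proposition}\label{p:init}
Let $u^\eps$ be a bounded family.

a) If $u^\eps(0)\to u_0$ in $L^2_{loc}$, then \eqref{init} holds with
\begin{equation}\label{wkb}
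\Gamma(y;z)=\int_0^y\real\sqrt{z+u_0(x)}\,dx .
\end{equation}

b) Condition \eqref{init} holds for some $\Gamma$ if and only if $\nu^\eps(0;x_1,x_2)$ converges vaguely for all $x_1<x_2$. These limits determine $\Gamma$.
\end{proposition}

\subsection{The steps of the proof}\

\medskip
I. In Section~\ref{s:weyl} we bound the derivatives of $\gamma^\eps$ using only the $L^2_{ul}$ norm of $u$. The bounds are uniform in $\eps$ and hold up to the real axis. We also expand $\gamma^\eps$ for large $z$.

\medskip
II. In Section~\ref{s:limit} we show that $|\gamma^\eps(P)-\gamma^\eps(P')|$ is close to $\eps\log\|M(P,P')\|$. Since $M$ is entire, every limit point of $\gamma^\eps$ satisfies (P1).

\medskip
III. In Section~\ref{s:comp} we show that if $v_1$ and $v_2$ satisfy (P1), then $|v_1-v_2|$ is subharmonic in $\C$. By (P2) it must vanish, so the limit point is unique.

\section{Bounds for the Weyl functions}\label{s:weyl}

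Let $\eta>0$ and $\Psi=\Psi_-$, and define
\[
(\rho,p,q)=\frac{\eta}{2H}\big(|\Psi_1|^2,\ \real(\Psi_2\bar\Psi_1),\ |\Psi_2|^2\big)
=\frac{\eta}{2\im m_-}\big(1,\ \real m_-,\ |m_-|^2\big).
\]
Then $\rho q=p^2+\eta^2/4$, and \eqref{H} becomes
\begin{equation}\label{flux}
\gamma^\eps_x=\rho,\qquad\gamma^\eps_t=4q-(2u+8\xi)\rho .
\end{equation}
Using $\eps H_x=2\rho H$ and the first equation in \eqref{lax} we find
\begin{equation}\label{ode}
\begin{aligned}
\eps\rho_x&=2p-2\rho^2,\\
\eps p_x&=q+(u+\xi)\rho-2\rho p,\\
\eps q_x&=2(u+\xi)p+\eta^2-2\rho q=2(u+\xi)p+\tfrac12\eta^2-2p^2 .
\end{aligned}
\end{equation}
For fixed $\eps,t,z$ the functions $\rho,p,q$ are bounded in $x$. Indeed, $u$ is bounded, so the equation for $\psi_-$ gives $|\Psi(x)|^2\le C\int_{x-1}^x|\psi_-|^2\le C'H(x)$. This justifies the integrations below.

For fixed $y$ we write $[F]=\int e^{-|x-y|}F\,dx$. Integration by parts gives $|[F_x]|\le[|F|]$.

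\begin{lemma}\label{l:bounds}
For small $\eps$, all $t$ and all $z$ with $\eta>0$ we have
\begin{equation}\label{unif}
\|\rho^4+p^2+q\|_{L^1_{ul}}\lesssim\jz^2,
\end{equation}
\begin{equation}\label{ptw}
|m_\pm|+\frac1{|\im m_\pm|}\le\Lambda:=\frac{C\jz^2}{\eps|\eta|}.
\end{equation}
\end{lemma}

\begin{proof}
The third equation in \eqref{ode} gives $\eps q_x+p^2\le(u+\xi)^2+\eta^2/2$. Hence
\[
[p^2]\le C\jz^2+\eps[q].
\]
Multiplying the first equation by $\rho^2$ gives $\frac\eps3(\rho^3)_x+\rho^4\le p^2$. Since $\rho^3\le\rho^4+1$, we obtain
\[
[\rho^4]\le2[p^2]+C .
\]
The second equation gives
\[
[q]\le\eps[|p|]+[|u+\xi|\rho]+2[\rho|p|]\lesssim[p^2]+[\rho^4]+\jz^2 .
\]
For small $\eps$ these three inequalities imply \eqref{unif}.

By \eqref{unif} and \eqref{ode}, the functions $\rho$, $q$, $\eps\rho_x$ and $\eps q_x$ are $O(\jz^2)$ in $L^1_{ul}$. Therefore $\rho+q\lesssim\eps^{-1}\jz^2$ pointwise. Now $1/\im m_-=2\rho/\eta$ and $|m_-|\le2q/\eta$, which proves \eqref{ptw} for $m_-$. Only the spatial equation was used, so the bound for $m_+$ follows by the reflection $x\to-x$.
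\end{proof}

\begin{cor}
For $|P-P'|\le1$ and $0<\ell\le1$ we have
\begin{equation}\label{holder}
|\gamma^\eps(P)-\gamma^\eps(P')|\lesssim\jz^2|P-P'|^{\frac13},
\end{equation}
\begin{equation}\label{lower}
\gamma^\eps(x+\ell,t)-\gamma^\eps(x,t)\gtrsim\ell^2\eta^2\jz^{-2}.
\end{equation}
\end{cor}

\begin{proof}
By \eqref{flux} and \eqref{unif}, $\|\gamma^\eps_x\|_{L^2_{ul}}+\|\gamma^\eps_t\|_{L^1_{ul}}\lesssim\jz^2$. This gives H\"older continuity of order $\frac12$ in $x$. Averaging over an interval of length $\ell$ then yields
\[
|\gamma^\eps(x,t)-\gamma^\eps(x,t')|\lesssim\jz^2\big(\ell^{\frac12}+\ell^{-1}|t-t'|\big),
\]
and we take $\ell=|t-t'|^{2/3}$. For \eqref{lower}, note that $\rho q\ge\eta^2/4$. By Cauchy--Schwarz, $\int_I\rho\int_Iq\ge\eta^2|I|^2/4$ for each interval $I$, and we apply \eqref{unif}.
\end{proof}

Next we measure the distance from the free solution, for which $m_-=\kappa$. Set
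\[
\sigma=\rho-\alpha,\qquad g=p-\alpha\rho,\qquad h=\rho|m_--\kappa|^2 .
\]
Since $\xi=\alpha^2-\beta^2$ and $\eta=2\alpha\beta$, we have
\begin{equation}\label{alg}
\rho h=g^2+\beta^2\sigma^2,\qquad q=h+2\alpha g+\xi\rho+2\alpha\beta^2 .
\end{equation}
The function $F=\Psi_2-\kappa\Psi_1$ solves $\eps F_x=u\Psi_1-\kappa F$, and $h=\eta|F|^2/(2H)$. Hence $\eps h_x=2ug-2(\rho+\alpha)h$. Together with \eqref{alg} this gives
\begin{equation}\label{dissip}
\eps h_x+2\alpha h+g^2+2\beta^2\sigma^2\le u^2 .
\end{equation}

\begin{lemma}\label{l:large}
Let $z$ lie on a fixed ray in the open upper half-plane, with $\alpha\ge1$. Then
\begin{align}
2|\kappa|^2\sigma&=\alpha u-\eps p_x+R_1,\label{expx}\\
\gamma^\eps_t+4\real\kappa^3&=\eps(4\alpha\rho-2p)_x+R_2,\label{expt}
\end{align}
where, with a constant which may depend on the ray,
\[
\|\sigma\|_{L^2_{ul}}+\|R_1\|_{L^1_{ul}}+\|R_2\|_{L^1_{ul}}\lesssim|\kappa|^{-1}.
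\]
\end{lemma}

\begin{proof}
Inserting \eqref{alg} into the second equation of \eqref{ode} gives \eqref{expx} with
\[
R_1=h+\sigma(u-2g-2\alpha\sigma).
\]
Inserting it into \eqref{flux} gives
\[
\gamma_t^\eps+4\real\kappa^3=4h+8\alpha g-4\xi\sigma-2\alpha u-2u\sigma .
\]
The first equation of \eqref{ode} reads $2g=\eps\rho_x+2\alpha\sigma+2\sigma^2$. We use it to eliminate the term $8\alpha g$. The terms linear in $\sigma$ and $u$ then add up to $4|\kappa|^2\sigma-2\alpha u$, and \eqref{expx} leads to \eqref{expt} with
\[
R_2=6h-4\sigma g+4\alpha\sigma^2 .
\]
Finally, since $\eps\le1\le\alpha$, \eqref{dissip} gives $\alpha[h]+[g^2]+\beta^2[\sigma^2]\le[u^2]\lesssim1$. On the ray $\alpha$ and $\beta$ are comparable to $|\kappa|$, and the bounds follow.
\end{proof}

\section{Limit points and subharmonicity}\label{s:limit}

\begin{proposition}\label{p:limit}
Every bounded family has a subsequence along which $\gamma^\eps$ converges locally uniformly in $\R^2\times(\C\setminus\R)$. Each such limit $\gamma$ has the following properties:
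\begin{enumerate}
\item $\gamma(0,0)=0$, and $y\mapsto\gamma(y,t)$ is a profile for each $t$.
\item $|\gamma(P)-\gamma(P')|$ is subharmonic in $\C$ for all $P,P'\in\R^2$.
\item $\gamma(x,t)$ satisfies \textup{(P2)}.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\delta_\eps(z)=\eps\log\Lambda$. This tends to zero locally uniformly off the real line, and also in $L^1_{loc}(\C)$. Since $H=|\psi_-|^2\im m_-$, \eqref{ptw} gives
\begin{equation}\label{harm}
\gamma^\eps=\eps\log|\psi_-|+O(\delta_\eps)\qquad\text{for }\eta>0 .
\end{equation}
The first term on the right is harmonic in $z$. By \eqref{holder} we have $|\gamma^\eps(P)|\lesssim(1+|P|)\jz^2$, with equicontinuity in $P$. Interior estimates for harmonic functions and the Arzel\`a--Ascoli theorem provide a convergent subsequence, with $\gamma(P)\in\mathcal H$. Part (1) follows from \eqref{holder} and \eqref{lower}.

For (2) we diagonalize the transfer matrix. Let
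\[
W=\begin{pmatrix}1&1\\m_-&m_+\end{pmatrix},\qquad\mu_\pm=\frac{\psi_\pm(P)}{\psi_\pm(P')}.
\]
Then
\begin{equation}\label{diag}
M(P,P')=W(P)\begin{pmatrix}\mu_-&0\\0&\mu_+\end{pmatrix}W(P')^{-1}.
\end{equation}
The imaginary parts of $m_\pm$ have opposite signs, so $\Lambda^{-1}\le|\det W|\le2\Lambda$ and $\|W^{\pm1}\|\lesssim\Lambda^2$. Taking determinants in \eqref{diag} gives $\eps\log|\mu_-\mu_+|=O(\delta_\eps)$. With \eqref{harm} we obtain
\begin{equation}\label{mu}
\eps\log|\mu_\mp|=\pm\big(\gamma^\eps(P)-\gamma^\eps(P')\big)+O(\delta_\eps),
\end{equation}
and therefore
\begin{equation}\label{key}
\eps\log\|M(P,P';z)\|=|\gamma^\eps(P;z)-\gamma^\eps(P';z)|+O(\delta_\eps(z)).
\end{equation}
By symmetry this holds for $\eta<0$ as well. The left side is subharmonic in $\C$ because $M$ is entire. The right side converges to $|\gamma(P)-\gamma(P')|$ in $L^1_{loc}(\C)$, by dominated convergence. This proves (2).

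For (3), the growth bound was noted above. Put $\tilde\gamma=\gamma-\real(\kappa x-4\kappa^3t)$ and take $z$ as in Lemma~\ref{l:large}. Then $\|\tilde\gamma_x(t)\|_{L^2_{ul}}\lesssim|\kappa|^{-1}$ for all $t$. Fix $\chi\in C_0^\infty(0,1)$ with $\int\chi=1$, and test \eqref{expt} against $\chi$. For fixed $z$ the term with the factor $\eps$ disappears in the limit, by \eqref{unif}. Hence
\[
\Big|\int\chi(x)\big(\tilde\gamma(x,t)-\tilde\gamma(x,0)\big)dx\Big|\lesssim|t|\,|\kappa|^{-1}.
\]
Since $\tilde\gamma(0,0)=0$, we conclude that $|\tilde\gamma(x,t)|\lesssim(1+|x|+|t|)|\kappa|^{-1}$.
\end{proof}

The next result is a local form of the Thouless formula.

\begin{proposition}\label{p:dos}
Along a subsequence as in Proposition~\ref{p:limit}, the convergence \eqref{dos} holds.
\end{proposition}

\begin{proof}
Take $P=(x_2,t)$ and $P'=(x_1,t)$. The zeros of the entry $M_{12}$ are simple, and they are the points $z$ for which $-z$ is a Dirichlet eigenvalue. Thus $2\pi\nu^\eps=\Delta_z(\eps\log|M_{12}|)$. By \eqref{diag},
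\[
M_{12}=\frac{\mu_+-\mu_-}{m_+(P')-m_-(P')}.
\]
By \eqref{lower} we have $\gamma(P)>\gamma(P')$ off the real line. So \eqref{mu} shows that $\eps\log|M_{12}|\to\gamma(P)-\gamma(P')$ locally uniformly there.

By \eqref{key} and the mean value inequality, the subharmonic functions $\eps\log|M_{12}|$ are locally uniformly bounded above in $\C$. Such a sequence is precompact in $L^1_{loc}$ unless a subsequence tends to $-\infty$ locally uniformly \cite[Theorem 4.1.9]{Ho}. Hence the convergence holds in $L^1_{loc}(\C)$, and we take Laplacians.
\end{proof}

\section{A comparison principle}\label{s:comp}

In this section all derivatives are taken in the $z$ plane. Our functions need not be continuous up to the real line, so their level sets need not be open. We therefore work with a weak notion of subsolution.

Let $A\subset\C$ be measurable. A \emph{test function on $A$} is a bounded, nonnegative, compactly supported $\phi\in H^1(\C)$ which vanishes almost everywhere outside $A$. We call $w\in H^1_{loc}(\C)$ a \emph{subsolution on $A$} if $\int\nabla w\cdot\nabla\phi\le0$ for every such $\phi$.

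\begin{lemma}\label{l:sub}
a) Let $D$ be an open disc and $c\in\R$. If $w$ is a subsolution on $D\cap\{w>c\}$, then $(w-c)^+$ is subharmonic in $D$.

b) Let $w\in\mathcal H$ be such that $|w|$ is subharmonic in $\C$. Then $w\in H^1_{loc}\cap L^\infty_{loc}(\C)$, and $\pm w$ is a subsolution on $\{\pm w>0\}$. In particular $w^+$ and $w^-$ are subharmonic in $\C$.
\end{lemma}

\begin{proof}
a) Let $0\le\chi\in C_0^\infty(D)$ and $\theta_s=\min\{(w-c)^+/s,1\}$. Testing with $\chi\theta_s$ and dropping the nonnegative term $\chi\nabla w\cdot\nabla\theta_s$, we get $\int\theta_s\nabla w\cdot\nabla\chi\le0$. Now let $s\to0$.

b) A nonnegative subharmonic function is locally bounded, and it lies in $H^1_{loc}$ by Caccioppoli's inequality. Off the real line $|\nabla w|=|\nabla|w||$ almost everywhere. Hence $w$ is in $H^1$ on each upper half-disc, and being even it belongs to $H^1_{loc}(\C)$. Let $\phi$ be a test function on $\{w>0\}$. Then $\nabla\phi=0$ almost everywhere outside this set, so
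\[
\int\nabla w\cdot\nabla\phi=\int\nabla|w|\cdot\nabla\phi\le0 .
\]
The same argument applies to $-w$. The last assertion follows from a).
\end{proof}

\begin{proposition}\label{p:comp}
Let $\Gamma$ be a profile, and let $v_1,v_2\in\mathcal H$ satisfy \textup{(P1)}. Then $|v_1-v_2|$ is subharmonic in $\C$.
\end{proposition}

\begin{proof}
Let $w=v_1-v_2$. By symmetry it suffices to show that $w^+$ is subharmonic in each disc $D$. For every $y$ we can write
\[
w=(v_1-\Gamma(y))+(\Gamma(y)-v_2).
\]
By Lemma~\ref{l:sub}~b), $w\in H^1_{loc}\cap L^\infty_{loc}$, and $w$ is a subsolution on
\[
A_y=\{v_2<\Gamma(y)<v_1\}.
\]
We will cover $D\cap\{w>3\delta\}$ by finitely many of these sets, for any given $\delta>0$.

The functions $(v_1-\Gamma(y))^+$ are subharmonic by Lemma~\ref{l:sub}. They decrease to zero at each nonreal point as $y\to+\infty$. Hence they tend to zero in $L^1_{loc}$, and by the mean value inequality also uniformly in $D$. The same holds for $(\Gamma(y)-v_2)^+$ as $y\to-\infty$. Using the continuity of $\Gamma$ in $y$, we can therefore choose $y_0<\dots<y_n$ such that in $D\setminus\R$
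\[
\Gamma(y_0)\le v_2+\delta,\qquad\Gamma(y_n)\ge v_1-\delta,\qquad\Gamma(y_{k})-\Gamma(y_{k-1})\le\delta .
\]
Define
\[
\omega_k=\big(\min\{v_1-\Gamma(y_k),\ \Gamma(y_k)-v_2\}\big)^+,\qquad\omega=\sum_k\omega_k .
\]
These functions lie in $H^1_{loc}\cap L^\infty_{loc}$, and $\omega_k$ vanishes outside $A_{y_k}$.

Consider a nonreal point of $D$ where $w>3\delta$. Let $k$ be the first index for which $\Gamma(y_k)\ge v_2+\delta$ at that point. Then $\Gamma(y_k)\le v_2+2\delta\le v_1-\delta$, so $\omega\ge\omega_k\ge\delta$ there. Thus every test function $\phi$ on $D\cap\{w>3\delta\}$ splits as
\[
\phi=\sum_k\frac{\omega_k}{\max\{\omega,\delta\}}\,\phi ,
\]
and the $k$-th summand is a test function on $A_{y_k}$. It follows that $w$ is a subsolution on $D\cap\{w>3\delta\}$. By Lemma~\ref{l:sub}~a), $(w-3\delta)^+$ is subharmonic in $D$. We conclude by letting $\delta\to0$.
\end{proof}

\begin{lemma}\label{l:PL}
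Let $s\ge0$ be subharmonic in $\C$ with $s=O(\jz^2)$, and suppose that $s\to0$ along each nonreal ray. Then $s=0$.
\end{lemma}

\begin{proof}
The six rays $\arg z=\frac\pi6+\frac{k\pi}3$ are nonreal, and they cut the plane into sectors of opening $\frac\pi3$. By the Phragm\'en--Lindel\"of principle $s$ is bounded in each sector. A bounded subharmonic function in $\C$ is constant, and here the constant is zero.
\end{proof}

Proposition~\ref{p:comp} and Lemma~\ref{l:PL} together give:

\begin{cor}\label{c:unique}
For each profile $\Gamma$ and each $(x,t)$, the problem \textup{(P1)--(P2)} has at most one solution.
\end{cor}

\section{Proof of the main theorems}\label{s:proof}

\subsection{Proof of Theorem \ref{t:main}}
Let $\gamma$ be any limit point given by Proposition~\ref{p:limit}. By \eqref{init} we have $\gamma(y,0)=\Gamma(y)$, so $\Gamma$ is a profile. Taking $P'=(y,0)$ in Proposition~\ref{p:limit} shows that $\gamma(x,t)$ solves (P1)--(P2). By Corollary~\ref{c:unique} all limit points coincide. This proves part (1), and part (3) follows from Proposition~\ref{p:dos}.

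For part (2), fix $t$ and let $U$ be a weak limit point of $u^\eps(t)$ in $L^2_{loc}$. We take $z=2i\tau^2$, so that $\kappa=\tau(1+i)$, divide \eqref{expx} by $\tau$, and let $\eps\to0$. The term $\eps p_x$ tends to zero in the sense of distributions, and we obtain
\[
\|4\tau(\gamma_x-\tau)-U\|_{L^1_{ul}}\lesssim\tau^{-2}.
\]
This implies \eqref{trace}, which determines $U$. \qed

\subsection{Proof of Proposition \ref{p:init}}
a) Fix $t=0$ and $z$ with $\eta>0$. Let $\rho^*$ be a weak limit point of $\rho$ in $L^2_{loc}$. The spatial equation in \eqref{lax} is unchanged if $(u,z)$ is replaced by $(u-c,z+c)$ with $c\in\R$. Writing $\sqrt{z+c}=\alpha_c+i\beta_c$, we obtain from \eqref{dissip}
\[
\eps\partial_xh_c+2\beta_c^2(\rho-\alpha_c)^2\le(u-c)^2 .
\]
Here $0\le h_c\le2q+2|z+c|\rho$ is bounded in $L^1_{ul}$. Passing to the limit and using weak lower semicontinuity, we get
\[
2\beta_c^2(\rho^*-\alpha_c)^2\le(u_0-c)^2\qquad\text{almost everywhere.}
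\]
Outside one null set this holds for all rational $c$, and hence for all real $c$. We choose $c=u_0(x)$. Since $\beta_c>0$, it follows that $\rho^*(x)=\real\sqrt{z+u_0(x)}$, which gives \eqref{wkb}.

b) If \eqref{init} holds, the measures converge by Theorem~\ref{t:main}. Conversely, let $\Gamma_1,\Gamma_2$ be the initial values of two limit points for which the measures $\nu^\eps(0;x_1,x_2)$ have the same limits. By Proposition~\ref{p:dos} and $\Gamma_j(0)=0$, the function $\Gamma_1(y)-\Gamma_2(y)$ is harmonic in $\C$. By (P2) and Lemma~\ref{l:PL} it vanishes. Compactness now gives \eqref{init}. \qed

\subsection{Proof of Theorem \ref{t:kdv}}
For fixed $\eps$, equation \eqref{kdv} is globally well-posed in $L^2(\R)$ and in $L^2(\T)$, the $L^2$ norm is conserved, and $H^\infty$ data give $H^\infty$ solutions \cite{BS,Bo}. We regard functions on $\T$ as periodic functions on $\R$.

Let $\eps=\eps_n\to0$ and $u_0^\eps\to u_0$ in $L^2$. For each $\eps$ choose an $H^\infty$ solution which is within $\eps$ of $u^\eps$ in $L^2$ for $|t|\le1/\eps$. These solutions form a bounded family. By Proposition~\ref{p:init}~a) and Theorem~\ref{t:main} they converge weakly at each time, to a limit which depends only on $u_0$. The same is then true of $u^\eps$. For a test function $\chi$, the equation shows that $t\mapsto\int\chi u^\eps(t)\,dx$ is Lipschitz uniformly in $\eps$. Hence the convergence is locally uniform in time. This proves (1) and (2).

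For (3), let $u_{0,n}\to u_0$ in $L^2$, with solutions $u_n^\eps$ and limits $U_n$. Fix $t$ and a metric for the weak topology on a large ball of $L^2$. By (1) there is $\eps_n<1/n$ such that $u_n^{\eps_n}(t)$ is within $1/n$ of $U_n(t)$. By (2), $u_n^{\eps_n}(t)\to U(t)$ weakly. Hence $U_n(t)\to U(t)$ weakly. \qed

\section{The kinetic equation}\label{s:kinetic}

Let $\gamma$ be as in Theorem~\ref{t:main}, and define
\[
f=\frac1{2\pi}\Delta_z\gamma_x,\qquad j=-\frac1{2\pi}\Delta_z\gamma_t .
\]
By \eqref{dos}, $f$ is the density of states per unit length, and $j$ is its current. A difference of locally bounded subharmonic functions is defined at every point as the limit of its averages over small discs. We use these values on the real line.

\begin{theorem}\label{t:kinetic}
For almost every $(x,t)$, the functions $\gamma_x$ and $\gamma_t$ are differences of locally bounded subharmonic functions of $z$, and $f\ge0$ and $j$ are Radon measures on the real line. They satisfy
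\begin{equation}\label{kin}
f_t+j_x=0,\qquad\gamma_x\,j+\gamma_t\,f=0 .
\end{equation}
The first identity holds in the sense of distributions. The second is an identity of measures for almost every $(x,t)$.
\end{theorem}

\begin{proof}
The first identity is immediate from the definitions. By \eqref{flux} and \eqref{ode},
\[
\gamma_t^\eps=4\eps p_x+\rho(8p-6u-12\xi).
\]
Hence \eqref{unif} shows that $\gamma_x,\gamma_t\in L^{4/3}_{loc}(\R^2\times\C)$. Difference quotients of $\gamma$ in a fixed space-time direction therefore converge in $L^1_{loc}(\R^2\times\C)$. Along a subsequence they converge in $L^1_{loc}(\C)$ for almost every $(x,t)$.

These quotients lie in $\mathcal H$, and their absolute values are subharmonic by Proposition~\ref{p:limit}. So for almost every $(x,t)$ the same is true of $\gamma_x\ge0$ and of $w_c=\gamma_t+c\gamma_x$ for all rational $c$. The assertions about $\gamma_x$, $\gamma_t$, $f$ and $j$ now follow from Lemma~\ref{l:sub}.

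If $w$ is a difference of locally bounded subharmonic functions, then its radial mollifications $w_s$ converge to $w$ everywhere, locally boundedly, and in $H^1_{loc}$. Passing to the limit in $w_s\Delta w=\operatorname{div}(w_s\nabla w)-\nabla w_s\cdot\nabla w$ gives
\[
w\Delta w=\operatorname{div}(w\nabla w)-|\nabla w|^2 .
\]
The right side is the same for $w_c$ and for $|w_c|$. Hence $w_c\Delta w_c=|w_c|\Delta|w_c|\ge0$.

Let $f'$ and $j'$ be the densities of $f$ and $j$ with respect to $f+|j|$. We have shown that, almost everywhere for this measure,
\[
(\gamma_t+c\gamma_x)(cf'-j')\ge0
\]
for all rational $c$, and hence for all real $c$. The discriminant of this polynomial in $c$ is $(\gamma_tf'+\gamma_xj')^2$, so it must vanish.
\end{proof}

Where $\gamma_x>0$, \eqref{kin} says that the states move with the velocity $s=-\gamma_t/\gamma_x$. To recognize the usual form, consider a gas without radiation. By this we mean that for $z=\kappa^2$, $\kappa>0$,
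\[
\gamma_x=\kappa-\int_0^\infty G(\kappa,\mu)f(d\mu),\qquad
\gamma_t=-4\kappa^3+\int_0^\infty G(\kappa,\mu)j(d\mu),\qquad G=\log\Big|\frac{\kappa+\mu}{\kappa-\mu}\Big|,
\]
with the measures written in the variable $\mu=\sqrt z$. If also $\gamma_x>0$ for $\kappa>0$, then \eqref{kin} becomes
\[
f_t+(sf)_x=0,\qquad s(\kappa)=4\kappa^2+\frac1\kappa\int_0^\infty G(\kappa,\mu)\big(s(\kappa)-s(\mu)\big)f(d\mu),
\]
which is El's equation \cite{El}. We do not claim that arbitrary weak solutions of \eqref{kin} are unique. The uniqueness in Theorem~\ref{t:main} comes from the integrated form (P1).

\section{The defocusing NLS equation}\label{s:nls}

We now prove Theorem~\ref{t:nls}. Section~\ref{s:comp} applies without change, so only the estimates and the initial profile have to be reconsidered.

Equation \eqref{nls} is globally well-posed in $H^1$, with persistence of regularity, and it conserves the mass and the energy $\int|\eps u_x|^2+|u|^4dx$. As in Section~\ref{s:proof}, we may thus assume that the $u^\eps$ are $H^\infty$ solutions with
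\begin{equation}\label{nlsb}
\sup_{\eps,t}\big(\|\eps u^\eps_x\|_{L^2_{ul}}+\|u^\eps\|_{L^4_{ul}}\big)\le K,\qquad u^\eps(0)=a^\eps e^{iS/\eps},\quad a^\eps\to a\text{ in }L^2_{loc}.
\end{equation}
The proof of convergence of $|u^\eps|^2$ uses only \eqref{nlsb} and the boundedness of each solution and its derivatives on strips. In particular it also covers smooth solutions on a nonzero background which satisfy \eqref{nlsb}.

\subsection{The Weyl solutions}
The Lax pair is
\[
\eps\Psi_x=\begin{pmatrix}-iz&u\\\bar u&iz\end{pmatrix}\Psi,\qquad
\eps\Psi_t=\begin{pmatrix}-2iz^2-i|u|^2&2zu+i\eps u_x\\2z\bar u-i\eps\bar u_x&2iz^2+i|u|^2\end{pmatrix}\Psi .
\]
The transfer matrix is again entire, with $\det M=1$ and $\|M(\bar z)\|=\|M(z)\|$. For $\eta>0$ we define the Weyl solutions $\Psi_\pm$ as before. The quantity $H=|\Psi_1|^2-|\Psi_2|^2$ satisfies $\eps H_x=2\eta|\Psi|^2$, so it is positive for $\Psi_-$ and negative for $\Psi_+$. Hence
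\[
\Psi_-=\psi_-\begin{pmatrix}1\\m_-\end{pmatrix},\qquad\Psi_+=\psi_+\begin{pmatrix}m_+\\1\end{pmatrix},\qquad|m_\pm|<1,
\]
and we normalize by $\psi_\pm(0,0)=1$.

For $\Psi=\Psi_-$ define $\gamma^\eps$ by \eqref{gamma}, and put
\[
\rho=\frac{\eta|\Psi|^2}H,\qquad p=\frac{2\eta\bar\Psi_1\Psi_2}H,\qquad\sigma=\rho-\eta .
\]
These functions are bounded for fixed $\eps,t,z$, as in Section~\ref{s:weyl}. We have $\rho^2=\eta^2+|p|^2$, so $0\le\sigma\le\min\{|p|,|p|^2/(2\eta)\}$. The Lax pair gives
\begin{equation}\label{nlsflux}
\gamma_x^\eps=\rho,\qquad\gamma_t^\eps=4\xi\rho-2\im(up),
\end{equation}
\begin{equation}\label{nlsode}
\eps\rho_x=2\real(up)+2\eta^2-2\rho^2,\qquad\eps p_x=2i\xi p+2\rho\bar u-2\rho p .
\end{equation}

The first equation in \eqref{nlsode} implies $\eps\sigma_x+|p|^2\le|u|^2$. Thus $[|p|^2]\le[|u|^2]+\eps[|p|]$, and $\|p\|_{L^2_{ul}}\lesssim1$. By \eqref{nlsflux} this gives \eqref{holder}, while $\rho\ge\eta$ replaces \eqref{lower}. It also gives $\|\eps\rho_x\|_{L^1_{ul}}\lesssim1$, so $\rho\lesssim\eta+\eps^{-1}$ pointwise and
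\[
1-|m_-|^2=\frac{2\eta}{\rho+\eta}\gtrsim\frac{\eps\eta}{\jz}.
\]
Now take $W=\left(\begin{smallmatrix}1&m_+\\m_-&1\end{smallmatrix}\right)$, for which $|\det W|\ge1-|m_-|$. Then \eqref{harm}--\eqref{key} hold as before. So do the compactness statement and parts (1) and (2) of Proposition~\ref{p:limit}.

\subsection{Large $z$}
Let $z$ lie on a fixed nonreal ray with $\eta\ge1$, and put $r=p-i\eta\bar u/z$. By \eqref{nlsode},
\[
\eps r_x=(2i\xi-2\rho)r+\frac{2\xi}z\sigma\bar u-\frac{i\eta}z\eps\bar u_x .
\]
Consequently
\[
\frac\eps2(|r|^2)_x+\Big(2\eta-\frac12\Big)|r|^2\le\sigma|u|^2+\frac12|\eps u_x|^2 .
\]
The right side is bounded in $L^1_{ul}$, so $\|r\|_{L^2_{ul}}\lesssim\eta^{-1/2}$. Since $|p|\le|r|+|u|$, we have $\sigma\le2|r|+2|u|^2/\eta$, and thus $\|\sigma\|_{L^2_{ul}}\lesssim\eta^{-1/2}$ as well. With errors measured in $L^1_{ul}$ we obtain
\begin{equation}\label{nlsexp}
2\eta\sigma=|p|^2-\sigma^2=\frac{\eta^2}{|z|^2}|u|^2+O(\eta^{-\frac12}),\qquad
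\im(up)=\frac{\xi\eta}{|z|^2}|u|^2+O(\eta^{-\frac12}).
\end{equation}
The leading terms cancel in \eqref{nlsflux}, which leaves
\[
\gamma_x^\eps-\eta=O(\eta^{-1}),\qquad\gamma_t^\eps-4\xi\eta=O(\eta^{-\frac12}).
\]
Therefore each limit point satisfies (P2) with $\real(\kappa x-4\kappa^3t)$ replaced by $|\eta|(x+4\xi t)$.

\subsection{The initial profile}
At $t=0$ put $\tilde p=pe^{iS/\eps}$. Then $(\rho,\tilde p)$ solves \eqref{nlsode} with $(u,\xi)$ replaced by $(a^\eps,\xi+S'/2)$. For $c=(a_c,s_c)\in\C\times\R$, let $(\rho_c,p_c)$ be the constant solution of \eqref{nlsode} with $(u,\xi)$ replaced by $(a_c,\xi+s_c/2)$ which comes from the exponential Weyl solution. It depends continuously on $c$, and
\[
\rho_c=\real\sqrt{|a_c|^2-(z+s_c/2)^2},\qquad\rho_c^2=\eta^2+|p_c|^2 .
\]
The function $h=\rho\rho_c-\real(\tilde p\bar p_c)-\eta^2$ is nonnegative by Cauchy--Schwarz. Differentiating it gives
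\[
\eps h_x+2(\rho+\rho_c)h=2\real\big((a^\eps-a_c)(\rho_c\tilde p-\rho p_c)\big)+(S'-s_c)\im(\tilde p\bar p_c).
\]
Hence
\[
\eps h_x+2\rho_ch\le\rho\rho_c\big(4|a^\eps-a_c|+|S'-s_c|\big).
\]

Let $(\rho^*,p^*)$ be a weak limit point of $(\rho,\tilde p)$ in $L^2_{loc}$. By convexity $\rho^*\ge(\eta^2+|p^*|^2)^{1/2}$. We pass to the limit in the last inequality for a countable dense set of $c$, and then take $c=(a(x),S'(x))$. For almost every $x$ this yields
\[
\rho^*\rho_c\le\eta^2+\real(p^*\bar p_c)\le(\eta^2+|p^*|^2)^{\frac12}\rho_c\le\rho^*\rho_c .
\]
Equality in Cauchy--Schwarz forces $p^*=p_c$, and then $\rho^*=\rho_c$. So \eqref{init} holds with
\[
\Gamma(y;z)=\int_0^y\real\sqrt{|a|^2-(z+S'/2)^2}\,dx .
\]

\subsection{Conclusion}
By Proposition~\ref{p:comp} and Lemma~\ref{l:PL}, $\gamma^\eps$ has only one limit point $\gamma$. By \eqref{nlsexp} with $z=i\tau$, each weak limit point $n$ of $|u^\eps(t)|^2$ satisfies
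\[
\int_{x_1}^{x_2}n\,dx=\lim_{\tau\to\infty}2\tau\big(\gamma(x_2,t;i\tau)-\gamma(x_1,t;i\tau)-\tau(x_2-x_1)\big).
\]
Hence $|u^\eps(t)|^2$ converges weakly for each $t$.

Finally, the current $J^\eps=\eps\im(\bar u^\eps u_x^\eps)$ is bounded in $L^\infty_tL^{4/3}_x$ by the conservation of energy, and $\partial_t|u^\eps|^2+2\partial_xJ^\eps=0$. This shows that the convergence of $|u^\eps|^2$ is locally uniform in time. It also shows that two weak limit points of $J^\eps$ have the same $x$ derivative. Both belong to $L^\infty_tL^{4/3}_x$, so they coincide. This completes the proof of Theorem~\ref{t:nls}. \qed

\end{document}
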